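\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\hX}{\widehat{\mathcal X}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
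\DeclareMathOperator{\im}{Im}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[The homology of strata in large genus]{Framed mapping class groups and the homology\\ of strata in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the homology of every stratum of abelian differentials in degrees that are small compared to the genus. Once the differentials negated by an involution are removed, each non-hyperelliptic component has the homology of its framed mapping class group, with arbitrary twisted coefficients. The removed Prym loci contribute their own cohomology as a direct summand. As applications, we compute the rational Picard groups of these components in large genus, and we show that the fourth Betti number of $\cH^{\mathrm{odd}}(2g-2)$ is eventually periodic in $g$ but not eventually constant.
\end{abstract}

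\maketitle

\section{Introduction}

Let $\kappa=(\kappa_1,\dots,\kappa_n)$ be a partition of $2g-2$, and let $\cH$ be a non-hyperelliptic component of the stratum of abelian differentials with labeled zeros of orders $\kappa$. We regard $\cH$ and $\PP\cH=\cH/\C^*$ as orbifolds. The horizontal direction of a differential frames the complement of its zeros. Let $\phi$ be the isotopy class of this framing. Its stabilizer $\PMod[\phi]$ in the pure mapping class group is the \emph{framed mapping class group}, and monodromy defines a map
\[
\PP\cH\longrightarrow B\PMod[\phi].
\]
Calderon and Salter proved that this map is onto on fundamental groups for $g\ge5$ \cite{CS1}, and deduced the monodromy action on relative periods \cite{CS2}. Behind their work lies a question going back to Kontsevich and Zorich \cite{KZ1}: how much of the topology of a stratum is accounted for by a mapping class group? In this paper we answer the question for homology in low degrees.

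Call $(X,\omega)$ \emph{symmetric} if $X$ has a holomorphic involution $\iota$ with $\iota^*\omega=-\omega$. Let $\cH^\circ\subset\cH$ be the dense open set of differentials that are not symmetric.

\begin{maintheorem}\label{A}
For every $k$ there is a $g(k)$ such that the following holds for all $g\ge g(k)$, all partitions $\kappa$ of $2g-2$, and all non-hyperelliptic components $\cH$. The map
\[
\PP\cH^\circ\longrightarrow B\PMod[\phi]
\]
induces an isomorphism on homology and cohomology in degrees at most $k$, with coefficients in any $\PMod[\phi]$-module.
\end{maintheorem}

There is no hypothesis on $\kappa$. In particular the theorem covers the minimal stratum.

\para{The cohomology of strata}
A symmetric differential is the orientation cover of a quadratic differential on $X/\iota$. By a \emph{Prym locus} of $\cH$ we mean a component $F$ of the moduli space of triples $(X,\omega,\iota)$ with $(X,\omega)\in\cH$. If $X/\iota$ has genus $h$ and $\iota$ has $\nu$ orbits on the zeros, then $F$ is immersed in $\cH$ with complex codimension
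\[
c(F)=2h+\nu-1 .
\]
This number can stay bounded as $g$ grows, so Prym loci can affect homology in low degrees. Our second theorem says exactly how. Write $\eta\in H^2(\PP\cH;\Q)$ for the Chern class of the tautological line bundle.

\begin{maintheorem}\label{B}
Let $g$ be large in terms of $k$, and let $0<i\le k$. For every $\PMod[\phi]$-module $V$, pullback and the Gysin maps of the Prym loci give an isomorphism
\[
H^i(\PP\cH;V)\cong H^i(\PMod[\phi];V)\oplus\bigoplus_F H^{i-2c(F)}(\PP F;V).
\]
For $V=\Q$, the first summand is the degree $i$ part of the polynomial ring $\Q[\eta]$. Moreover
\[
H^i(\cH;\Q)\cong\bigoplus_F H^{i-2c(F)}(F;\Q).
\]
\end{maintheorem}

\begin{proof}
Outside a subset of large codimension, the Prym loci are embedded and disjoint (Lemma \ref{lem:prym}). Theorem \ref{A} shows that restriction from $\PP\cH$ to $\PP\cH^\circ$ is split surjective on cohomology, so the Gysin sequence splits as claimed.

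By Theorem \ref{thm:main}, a finite cover of $\cH^\circ$ has, in degrees at most $k$, the homology of the framed mapping class group of a surface with boundary. Randal-Williams \cite{RW} proved that these groups are rationally acyclic in a range that depends only on $g$ and grows with it. So $\cH^\circ$ is rationally acyclic in our range. This gives the last formula, and the Gysin sequence of $\cH^\circ\to\PP\cH^\circ$ gives the statement about $\eta$.
\end{proof}

In Section \ref{sec:more} we use Theorem \ref{B} to compute $\Pic(\PP\cH)\otimes\Q$. We also show there that for large $g$,
\[
\dim H^4(\cH^{\mathrm{odd}}(2g-2);\Q)=\begin{cases}1& g\equiv0,3\pmod 4,\\ 0& g\equiv1,2\pmod4.\end{cases}
\]
Thus the low-degree cohomology of strata need not be tautological, and the odd components of the minimal strata are not homologically stable.

\para{Strata over Teichm\"uller space}
Let $\widetilde\cH$ be a component of the preimage of $\PP\cH$ in the Teichm\"uller space $\T_{g,n}$. It is the homotopy fiber of $\PP\cH\to B\PMod[\phi]$.

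\begin{maintheorem}\label{C}
Let $g$ be large in terms of $k$, and let $0<i\le k$. Then $H_i(\widetilde\cH;\Z)$ is free abelian, with one generator for each lift to $\widetilde\cH$ of a Prym locus of complex codimension $i/2$.
\end{maintheorem}

This follows from Theorem \ref{thm:main}, Lemma \ref{lem:prym} and the long exact sequence of a pair.

\begin{remark}
The proof uses compactness and gives no explicit value of $g(k)$. It is also purely homological, and we make no claim about homotopy groups.
\end{remark}

\para{Earlier work}
The closest results concern strata with many simple zeros. For these, Tosteson \cite{T} and Chen--Larson \cite{CL} proved that the rational cohomology of $\PP\cH$ is $\Q[\eta]$ in a range, and Tosteson proved an integral homological $h$-principle. Their ranges are empty unless the number of simple zeros is at least about $g$. Tosteson asks whether an $h$-principle holds for other strata, and Theorem \ref{A} answers this. Salter \cite{S} determined the fundamental groups of strata with sufficiently many simple zeros.

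Some restriction on the degree is to be expected. Chen, Huang, Qiu and Yu \cite{CHQY} showed that the principal stratum is not aspherical for $g\ge3$; their work also applies Smith theory to loci of covers. Chen, Devkota, Grushevsky and M\"oller \cite{CDGM} found non-tautological cohomology on most strata.

Our strategy was suggested by the work of Ellenberg--Venkatesh--Westerland \cite{EVW} and Landesman--Levy \cite{LL} on Hurwitz spaces, where components with small monodromy cause the same difficulty as hyperelliptic surfaces do here. The surgeries we use go back to \cite{KZ2,EMZ,B}.

\para{Outline of the proof}
For a framed surface $S$, let $\X^\circ(S)$ be the space of non-symmetric translation surfaces marked by $S$. We show by induction on $k$ that $\widetilde H_k(\X^\circ(S))=0$ when the genus is large. There are three steps.
\begin{enumerate}
\item Every class comes from a surface of bounded genus, by grafting a small meromorphic surface of large genus into one of its zeros.
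\item Such a class vanishes if the meromorphic surface is not hyperelliptic.
\item The hyperelliptic case can be reduced to the non-hyperelliptic one.
\end{enumerate}
Section \ref{sec:strata} treats strata of bounded genus with many poles by algebraic geometry. This computes the homology of the marked Prym loci and is the input for Step (2). Sections \ref{sec:chords} and \ref{sec:boundary} prepare Step (1), by deforming any cycle until each of its surfaces has a collapsed saddle connection. Section \ref{sec:gadgets} contains Step (2) and the construction behind Step (3), which is the place where the absence of symmetry is used. The induction is completed in Section \ref{sec:proof}.

\section{Framed surfaces and marked strata}\label{sec:strata}

A space is \emph{$k$-acyclic} if it is nonempty and its reduced integral homology vanishes in degrees at most $k$. Unless we say otherwise, ``large'' means larger than a constant depending only on $k$.

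\subsection{Marked strata}
A \emph{framed surface} $S$ is a compact connected oriented surface with nonempty boundary, with a framing defined up to isotopy rel boundary. Each boundary circle is identified with the circle of directions at a cone point of angle $2\pi(\kappa_i+1)$, where $\kappa_i\ge0$, and the framing is horizontal there. We call the boundary circles \emph{vertices}. A vertex is a \emph{zero} if $\kappa_i>0$ and a \emph{marked point} otherwise. The horizontal directions at a vertex are its \emph{prongs}; they are alternately outgoing and incoming. The intervals between consecutive prongs are \emph{sectors}.

Let $\X(S)$ be the space of translation surfaces whose real blow-up is marked by $S$, compatibly with angles and framings. Markings are taken up to isotopy rel boundary. The periods give a local homeomorphism $z\colon\X(S)\to H^1(S,\partial S;\C)$. Let $\X^\circ(S)$ be the subset of non-symmetric surfaces. Marked points are ignored in the definition of symmetry.

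\begin{lemma}\label{lem:basic}\leavevmode
\begin{enumerate}
\item $\X(S)$ is a principal $\C$-bundle over the locus in $\T_{g,n}$ of curves carrying a differential with the given orders and absolute framing. Forgetting marked points is a homotopy equivalence on $\X$ and on $\X^\circ$.
\item The stabilizer $\Gamma\le\Mod(S)$ of the framing acts freely on $\X^\circ(S)$, and the quotient has the homotopy type of a finite complex.
\item If $g(S)\ge4$, then $\X^\circ(S)$ is nonempty.
\end{enumerate}
\end{lemma}

\begin{proof}
The refinements of a Teichm\"uller marking to an angle-preserving marking by $S$ differ by rotations through multiples of $2\pi$ at the vertices. This group $\Z^n$ acts transitively on the relative framings above a given absolute framing. The stabilizer is the diagonal, which is realized by the path $e^{i\theta}\omega$. This gives the bundle. The rest of (1) holds because forgetful maps of Teichm\"uller spaces are bundles with contractible fibers.

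The quotient in (2) is Zariski open in a stratum with marked prongs, and a translation automorphism fixing a prong is trivial.

Relative framings with given boundary values form two orbits under $\Mod(S)$, distinguished by the Arf invariant (\cite{RW}; see \cite[\S2.4]{CS2}). If all orders are even, both values occur on non-hyperelliptic components \cite{KZ2}. Otherwise, rotating the marking by $2\pi$ at a zero of odd order changes the invariant. A generic surface in a non-hyperelliptic component is not symmetric, and (3) follows.
\end{proof}

We often use the following observation. Involutions negating $\omega$ are isometries, so along a metrically convergent sequence of symmetric surfaces they subconverge to an involution of the limit with derivative $-1$.

\subsection{Strata with many equal singularities}
The next result extends to higher degrees an argument used for fundamental groups in \cite{DL,Sh,S}.

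\begin{proposition}\label{prop:RR}
Let $q\in\{1,2\}$ and $b\ne0$. Let $s$ be a smooth nowhere vanishing $q$-differential on a surface of genus $h$ with $n+m$ punctures. Suppose it has orders $a_1,\dots,a_n$ at the first $n$ punctures and order $b$ at each of the others. Let $\T(s)\subset\T_{h,n+m}$ be the locus of curves carrying a meromorphic $q$-differential with this divisor that is homotopic to $s$. If $m\ge4h+2k+4$, then $\T(s)$ is $k$-acyclic.
\end{proposition}

\begin{proof}
By counting three of the last punctures among the first, we may assume that $n\ge3$ and $m\ge4h+2k+1$. On a curve $(X,p,x)$, the section $s$ smoothly trivializes the degree zero bundle $K_X^q(-\sum a_ip_i-b\sum x_j)$. In this trivialization, the flat unitary connection has a class $\Phi\in H^1(\Sigma_h;\R)$, and $\T(s)=\Phi^{-1}(0)$. Consider
\[
\Psi=(\text{forget},\Phi)\colon\T_{h,n+m}\longrightarrow\T_{h,n}\times H^1(\Sigma_h;\R).
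\]
Over each $(X,p)$ this is, up to scaling and translation, the lift of the Abel--Jacobi map $x\mapsto\mathcal O(\sum x_j)$. Hence $\Psi$ is a surjective submersion. Each fiber is a covering space of the set $|L|^\circ$ of reduced divisors avoiding $p$ in a linear system $|L|\cong\PP^{m-h}$.

\para{Step 1: the homology of the fibers is locally constant}
Stratify $\Sym^mX$ by the multiplicities of a divisor, recording separately those at the $p_i$. Along each stratum this is locally a product, also as $(X,p)$ varies, so it is a Whitney stratification. A divisor in a stratum of codimension $c\le k+1+h$ has at least $m-2c\ge2h-1$ simple points outside $p$. Moving these points submerses onto $\Pic^mX$, so $|L|$ is transverse to that stratum. The strata of larger codimension have dimension less than $m-h-k-1$. Therefore the strata of codimension greater than $k+1$ meet $|L|$ in codimension greater than $k+1$.

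A generic $(k+1)$-plane $\Lambda\subset|L|$ avoids those strata and is transverse to the others. By the Lefschetz theorem \cite[II.1.2]{GM}, the inclusion $\Lambda\cap|L|^\circ\to|L|^\circ$ is $(k+1)$-connected for every such plane. The same is then true of its pullback to any covering space. The conditions on $\Lambda$ are open, so we can extend $\Lambda$ to a family over a neighborhood in the base of $\Psi$. By Thom's isotopy lemma, the spaces $\Lambda\cap|L|^\circ$ form a trivial bundle there. So for $i\le k$, the groups $H_i$ of the fibers of $\Psi$ form a locally constant sheaf. This sheaf is $R^{e-i}\Psi_!\Z$, where $e$ is the real dimension of the fibers.

\para{Step 2: comparison with the total space}
The base of $\Psi$ is a Euclidean space. The Leray spectral sequence with compact supports and Poincar\'e duality now show that each fiber has the homology of the total space in degrees at most $k$. So the fibers are $k$-acyclic. The same argument over $\T_{h,n}\times\{0\}$ shows that $\T(s)$ is $k$-acyclic.
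\end{proof}

\subsection{Symmetric loci}
Forget the marked points of $S$. Let $\iota$ be an involution of the resulting surface that preserves orientation and angles and negates a vector field representing the framing. Let $F_\iota\subset\X(S)$ be the set of surfaces having a symmetry isotopic to $\iota$. In period coordinates it is the anti-invariant subspace, so it has complex codimension $c(\iota)=2h+\nu-1$.

\begin{lemma}\label{lem:prym}
Let $g(S)$ be large. If $c(\iota)\le k$, then $F_\iota$ is $k$-acyclic. Distinct loci $F_\iota$ meet in codimension at least $g-1$. For $q\le k$, the group
\[
J_q(S):=H_q(\X(S),\X^\circ(S))
\]
is free abelian on the classes $j_\iota$ of small discs transverse to those $F_\iota$ with $2c(\iota)=q$.
\end{lemma}

\begin{proof}
The framing descends to a smooth quadratic differential $s$ on the quotient by $\iota$. Two quadratic differentials are homotopic if their pullbacks are, because pullback is injective on $H^1(\,\cdot\,;\Z)$. Hence $F_\iota$ is homotopy equivalent to $\T(s)$. The quotient has genus $h\le k$, and $s$ has at least $2g+2-4h-\nu$ simple poles, so Proposition \ref{prop:RR} applies.

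A surface with two symmetries has a nontrivial translation automorphism. The quotient by it has genus at most $(g+1)/2$, which gives the codimension bound. The last claim follows from the Thom isomorphism.
\end{proof}

\section{Complexes of chords}\label{sec:chords}

\subsection{Two topological lemmas}

\begin{lemma}\label{lem:select}
Let $P$ be a compact subset of a finite complex of dimension $k$. For $t\in P$, let $B_t$ be a simplicial complex with vertices in a fixed set. Suppose that each simplex of $B_t$ lies in $B_{t'}$ for all $t'$ near $t$. Suppose also that each $B_t$ is $(k-1)$-connected; this holds if $B_t$ is a nonempty flag complex in which any $2k+2$ vertices have a common neighbor.

Then there are continuous functions $\lambda_v\colon P\to[0,1]$, almost all zero, such that $\max_v\lambda_v=1$ and, for each $t$, the set $\{v: t\in\operatorname{supp}\lambda_v\}$ is a simplex of $B_t$ with at most $k+1$ vertices.
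\end{lemma}

\begin{proof}
For the criterion on flag complexes, see \cite[\S3]{Ka}. Give the $k$-skeleta the $\ell^1$ metric. Michael's theorem \cite[Theorem 1.2]{Mi} gives a continuous choice of a point $u(t)$ in the $k$-skeleton of $B_t$. Let $\lambda_v$ be a cutoff of the barycentric coordinate $u_v$, equal to $0$ below $1/(2k+2)$ and to $1$ from $1/(k+1)$ on.
\end{proof}

Suppose that each vertex of a complex $A$ carries one or two colors. Call a simplex \emph{rainbow} if no color occurs at two of its vertices. For a simplex $\rho$, let $A^\rho$ be the part of its link spanned by the vertices that share no color with $\rho$. Simplices may be empty.

\begin{lemma}\label{lem:color}
Let $L$ be a simplicial complex, and let $c$ be a map from the vertices of $A$ to those of $L$. For each simplex $\tau$ of $L$, let $A_\tau\subset A$ be a subcomplex, decreasing in $\tau$. Assume that
\begin{enumerate}
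\item $\tau\cup c(\rho)$ is a simplex of $L$ for every rainbow simplex $\rho$ of $A_\tau$, and
\item $A_\tau^\rho$ is $k$-connected whenever $|\tau|\le k+1$ and $|\rho|\le2k+2$.
\end{enumerate}
Then $L$ is $k$-connected.
\end{lemma}

\begin{proof}
We first check, by induction on $k$, that (2) makes the rainbow subcomplex of $A_\tau$ $k$-connected. Call a simplex $\rho$ bad if each of its vertices shares a color with another. A bad simplex has dimension $p\ge1$. By induction the rainbow subcomplex of $A_\tau^\rho$ is $(k-p)$-connected, since $(p+1)+2(k-p)+2\le2k+2$. The claim now follows from the link argument of \cite[\S2.1]{HV}.

Let $f$ map a sphere of dimension at most $k$ to the $k$-skeleton of $L$. Let $\tau(x)$ be the set of vertices with weight at least $1/(k+2)$ in $f(x)$. Then $f$ is homotopic to a map $f'$ with $f'(x)\in\tau(x)$. Lemma \ref{lem:select} gives a map $u$ such that $u(x)$ lies in a rainbow simplex of $A_{\tau(x)}$. By (1), $f'$ is linearly homotopic to $c\circ u$. This map is null-homotopic, because $u$ is null-homotopic in the rainbow subcomplex of $A_\emptyset$.
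\end{proof}

We take $A$ from the following list. Here $F$ is a compact connected surface of genus $g$ with boundary.
\begin{enumerate}
\item[(A1)] The complex of non-separating systems of arcs joining two given disjoint nonempty finite subsets of $\partial F$ is $(2g-3)$-connected \cite{H,W}.
\item[(A2)] The complex of disjoint one-holed subsurfaces of genus two, each tethered to a given nonempty finite union of intervals in $\partial F$, is $\frac{g-5}{3}$-connected \cite[Theorem D]{P}.
\item[(A3)] The complex of arcs from a given nonempty finite subset of $\partial F$ to $N$ given interior points, disjoint except on $\partial F$, is $(N-2)$-connected \cite[Proposition 7.2]{HW}.
\end{enumerate}

\subsection{Chords}

\begin{definition}
A \emph{chord} of $S$ is an isotopy class of embedded arc of winding number zero from an outgoing prong to an incoming prong. A set $\sigma$ of chords is a simplex of $K(S)$ if the chords are disjoint, endpoints included, if cutting along them leaves $S$ connected, and if every boundary circle of the cut surface contains an unused prong.

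A chord is a \emph{skew loop} at a zero $p$ if both its ends lie on $p$ and are not antipodal. The skew loops at $p$ span a subcomplex $K'(S,p)$.
\end{definition}

Given $\sigma\in K(S)$, make the framing tangent to $\sigma$ and cut along $\sigma$. Then shrink each side of each chord to a point, together with the quarter turn of boundary at either end. The result is a framed surface $S/\sigma$, and the link of $\sigma$ is $K(S/\sigma)$. The two points left by a chord are its \emph{scars}. Each scar is the midpoint of a sector, and the scars in a given sector are linearly ordered. A chord whose prongs are adjacent only to unused prongs shares its sectors with no other scar.

We say that $S/(\sigma\setminus e)$ arises from $S/\sigma$ by \emph{opening} $e$. If the scars of $e$ lie at different vertices, opening $e$ merges them into a zero and raises the genus by one. Otherwise it splits a vertex in two and preserves the genus.

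\begin{lemma}\label{lem:K}
Fix $k$ and $R$. If $g(S)$ is large in terms of $k$ and $R$, then the link in $K(S)$ of every simplex with at most $R$ vertices is $k$-connected. If the order of $p$ is large in terms of $k$ and $R$, then the same holds in $K'(S,p)$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:color} to the link $L$ of a simplex $\sigma$. Either some zero $p$ has large order, or $S$ has many vertices.

In the first case, choose many disjoint blocks of six consecutive prongs at $p$. These are the colors. Let $A_\tau$ be the complex (A2) of $S$ cut along $\sigma\cup\tau$, with tethers ending in the middle sectors of the blocks that $\sigma\cup\tau$ does not touch. A framed surface of genus two contains a non-separating curve of odd winding number. By connect-sums, which change winding numbers by $\pm2$ \cite[\S5.1]{CS2}, it contains one of winding number $1$. Join the second and fifth prongs of the block by an arc that follows the tether and crosses this curve once. Twisting about the curve makes the winding number of the arc zero. The resulting skew loop defines $c$, for $K$ and $K'$ alike.

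In the second case, the colors are the vertices. Choose an outgoing prong on half of them and an incoming prong on the others. Let $A_\tau$ be the complex (A1) of the cut surface, using only the vertices that $\sigma\cup\tau$ does not touch. Define $c$ by sliding the terminal end of an arc around its vertex until the winding number vanishes.

In both cases (1) holds by construction. Each $A_\tau^\rho$ is a complex of the same kind on a surface of large genus, which gives (2).
\end{proof}

\subsection{Collapsing chords}
We topologize the set
\[
\hX(S)=\bigsqcup_{\sigma\in K(S)}\X(S/\sigma),
\]
where $\sigma$ may be empty. Let $X\in\X(S/\sigma)$, and put
\[
C_\sigma=\{z\in H^1(S,\partial S;\C): \text{for each }e\in\sigma,\ z(e)=0\text{ or }\re z(e)>0\}.
\]
Triangulate $X$ by non-vertical segments, with auxiliary vertices if necessary. The vertical ray in the middle of a sector starts in a corner of one triangle. Insert at this corner a chain of new edges, one for each scar in the sector. For $z\in C_\sigma$ close to $z(X)$, these polygons remain embedded when their edge vectors are perturbed to have periods $z$. Gluing them gives a point of $\hX(S)$. Passing to a common subdivision shows that the germ of this construction does not depend on the triangulation. We take these neighborhoods in the convex sets $C_\sigma$ as charts.

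\begin{remark}\label{rem:converge}
Convergence can be recognized as follows. Suppose that some disjoint non-vertical saddle connections shrink to points, and that the surface cut along them converges to a connected translation surface in which each boundary circle has become a vertex. Turn each end of these saddle connections to the nearest prong. If the prongs so obtained are distinct, then the saddle connections form a simplex of $K(S)$ and the surfaces converge in $\hX(S)$. Indeed, any two ends at a vertex are then separated by a vertical direction. So the sides of the short saddle connections form chains that are graphs over the horizontal, and a triangulation of the limit lifts to polygons as above.
\end{remark}

The non-symmetric surfaces form an open subset $\hX^\circ(S)$. Put
\[
D=\hX(S)\setminus\X(S)=\bigcup_e\hX(S/e),\qquad D^\circ=D\cap\hX^\circ(S).
\]
The intersection of the sets $\hX(S/e)$ for $e\in\sigma$ is $\hX(S/\sigma)$ if $\sigma$ is a simplex, and is empty otherwise. These sets and $\X(S)$ are all convex in the charts. A map that is a weak equivalence over each member of a basis of open sets is a weak equivalence \cite[Theorem 6]{Mc}. Hence the inclusions $\X\subset\hX$ and $\X^\circ\subset\hX^\circ$ are weak equivalences. For the same reason, any union of sets $\hX(S/\sigma)$, or of sets $\hX^\circ(S/\sigma)$, has a Mayer--Vietoris spectral sequence.

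\section{Pushing cycles to the boundary}\label{sec:boundary}

\subsection{Creating a collapsed chord}
A cylinder is \emph{simple} if each of its boundary circles is a single saddle connection.

\begin{lemma}\label{lem:simple}
There is an $m=m(k)$ such that the surfaces having $m$ non-simple cylinders with disjoint interiors lie in a countable union of submanifolds of real codimension greater than $k$.
\end{lemma}

\begin{proof}
Choose two saddle connections $e_i,e_i'$ on one boundary circle of the $i$th cylinder, oriented so that $z(e_i)=\mu_iz(e_i')$ with $\mu_i>0$. Put $\ell_i=e_i-\mu_ie_i'$. The rank of the equations $\im(z(e_i)/z(e_i'))=0$ is at least the dimension of the span of the classes $\ell_i$. So it suffices to bound $m$ when this dimension is at most $k$.

Let $\Delta$ be the graph dual to the union of the boundaries of the cylinders. A combination of edges is null-homologous exactly when it pairs to zero with every cycle of $\Delta$. In particular $\Delta$ has no bridge. A simple cycle containing both $e_i$ and $e_i'$ enters the cylinder through one and leaves through the other. Hence $\ell_i$ is nonzero on every simple cycle that contains either edge, and $e_i,e_i'$ are not proportional in homology.

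All the $\ell_i$ lie in the span of a set $E$ of at most $2k$ edges, so they vanish on the cycles that avoid $E$. Thus no such cycle contains $e_i$ or $e_i'$, and these edges also lie in the span of $E$. Minimal relations among edges have coefficients $\pm1$, so this span contains at most $3^{2k}$ homology classes of edges.

Finally, let $\mathcal E\ne\mathcal E'$ be proportionality classes of edges. Removing $\mathcal E$ breaks $\Delta$ into bridgeless pieces, each incident to two ends of edges of $\mathcal E$, and $\mathcal E'$ lies in a single piece. So at most two cylinders have $e_i\in\mathcal E$ and $e_i'\in\mathcal E'$. This bounds $m$.
\end{proof}

\begin{proposition}\label{prop:push}
Let $g(S)$ be large. Every map $t\mapsto X_t$ from a finite complex $P$ of dimension at most $k$ to $\X(S)$ is homotopic in $\hX(S)$ to a map into $D$.
\end{proposition}

\begin{proof}
Put $d=\sum(\kappa_i+1)$. All implied constants depend only on $k$.

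\para{Step 1: slits}
By general position, we may assume that the vertical saddle connections of each $X_t$ span a subspace of dimension at most $k$ in relative homology. A \emph{slit} is a horizontal segment that avoids the vertices. Call a set of disjoint slits \emph{complete} if their interiors meet every vertical saddle connection and every infinite vertical ray. This is an open condition.

Each $X_t$ has a complete set of at most $2k+1$ slits. If there is no vertical saddle connection, any one slit will do. Otherwise, follow a generic horizontal leaf through a vertical saddle connection until it returns close to itself. This gives a closed curve, horizontal except for one short vertical jump. It crosses the given saddle connection, and all its crossings with vertical saddle connections are positive. Repeat this while some vertical saddle connection is uncrossed. The curves define independent functionals on the span of the vertical saddle connections, so there are at most $k$ of them. They enter every minimal component of the vertical flow and cross every vertical cylinder. Each can be replaced by one slit, or by two overlapping slits on nearby leaves if the leaf is closed.

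A small vertical displacement makes a complete set disjoint from any finitely many given slits. Apply Lemma \ref{lem:select}, taking as vertices the continuous families of such complete sets over open subsets of $P$, with adjacency given by disjointness. Scale the slits of the family $v$ by $\lambda_v$. We obtain a continuously varying complete set of $O(1)$ disjoint slits, some of which may be points. Call their endpoints \emph{tips}.

\para{Step 2: rectangles}
From each vertex and each tip, draw the vertical segments that run until they meet a slit, a vertex or a tip. These \emph{edges}, with the slits, cut $X_t$ into rectangles. A rectangle is \emph{ordinary} if it has no tip on its boundary. There are $d+O(1)$ ordinary rectangles and $O(1)$ others, and ordinary rectangles persist at nearby parameters. An ordinary rectangle $a$ has exactly one vertex on each vertical side. The saddle connection between them is its \emph{diagonal}; its period $z_a$ has positive real part.

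Let $G_t$ be the graph dual to this decomposition, with an arrow from left to right across each edge. It is connected, and the lengths of the edges form a positive circulation on it. So it is strongly connected. Its degrees are $O(1)$. The rectangles along one side of a slit form a directed path, which we call a \emph{lane}. We count each of the $O(1)$ remaining arrows as a lane too. Then the arrows are partitioned into $O(1)$ lanes, and each ordinary rectangle lies on two of them.

A closed walk in $G_t$ gives a curve that avoids the slits and is transverse to the vertical. \emph{Grafting} along it with weight $T$ lengthens each edge by $T$ for each crossing. This preserves $G_t$, and it changes $z_a$ only if the walk changes lanes at $a$.

\para{Step 3: a dichotomy}
Put $\epsilon=1/(4k+4)$. We claim that for some $\delta=\delta(k)>0$, either $G_t$ has $\delta d$ disjoint cycles of ordinary rectangles, or its arrows are covered by closed walks that change lanes at most $\epsilon d$ times in all.

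Close up each lane by a return path with as few changes of lane as possible. If the total number of changes exceeds $\epsilon d$, then some return path runs along some lane $\Lambda$ at least $cd$ times, where $c=c(k)>0$. By minimality, each of these runs lies earlier on $\Lambda$ than the preceding one. Follow the path from the end of one run to the start of the next, and return along $\Lambda$. This gives about $cd$ closed walks, which together use each arrow at most three times. Choose a cycle in each. Their total length is $O(d)$, so half of them have length $O(1)$. Each of those meets $O(1)$ others, and only $O(1)$ contain a non-ordinary rectangle. The claim follows.

The first alternative is an open condition. On the compact set where it fails, the curves given by the second persist locally. Choose finitely many such families of curves, with cutoff functions of which at most $k+1$ are nonzero at any point and one equals $1$ at each point of that set. Graft along them with $T$ times these weights, where $T$ exceeds the heights of all the original rectangles. Now every $t$ satisfies one of the following.
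\begin{enumerate}
\item[(I)] All but $O(1)$ edges are longer than $T$, and at least $d/2$ ordinary rectangles have $|\im z_a|<T$.
\item[(II)] $G_t$ has $\delta d$ disjoint cycles of ordinary rectangles.
\end{enumerate}
These conditions survive a small perturbation. Grafting is a translation in period coordinates. So by Lemma \ref{lem:simple}, we may also assume that no grafting of $X_t$ with integer weights has $m$ non-simple cylinders with disjoint interiors.

\para{Step 4: two kinds of moves}
Divide each ordinary rectangle by its diagonal, and each other rectangle by its horizontal midline. Call a closed interval $J$ in a slit \emph{regular} if it contains no corner of a non-ordinary rectangle. Let $R(J)$ be the polygon swept out by moving $J$ up and down as far as the dividing segments. Disjoint intervals give polygons with disjoint interiors.

We describe two kinds of paths from $X_t$, each of which ends by collapsing one saddle connection and leaves the surface connected. Each has a \emph{support}, which is a finite union of regular intervals. The surface outside the corresponding polygons does not change.

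\emph{Transfers.} Let $a,a'$ be ordinary rectangles whose bottom sides lie on a common slit and whose top sides lie on a common slit. Let $J$ be the smallest interval containing the bottom sides, and define $J'$ likewise for the top sides. Suppose that $J$ and $J'$ are regular, that all edges ending on them are longer than $T$, and that $|\im z_a|<T$. For $\lambda\in[0,1]$, replace
\[
(z_a,z_{a'})\quad\text{by}\quad((1-\lambda)z_a,\ z_{a'}+\lambda z_a).
\]
In the chain of diagonals above $J$, the vertices between $a$ and $a'$ move by $\pm\lambda z_a$. So the chain remains a graph above $J$. In the same way, the chain below $J'$ remains a graph below $J'$. At $\lambda=1$ the diagonal of $a$ collapses. The support is $J\cup J'$.

\emph{Cylinder moves.} Let $\gamma$ be a cycle of ordinary rectangles whose horizontal sides are regular. These sides form the support. Grafting along $\gamma$ with a large integer weight creates a cylinder, and we claim that the maximal such cylinder lies in the polygons over the support. Each run of $\gamma$ along a lane lies in a polygon $R(J)$. Glue these polygons along the diagonals at which $\gamma$ changes lanes. This gives an immersed annulus with core $\gamma$, and each corner of its boundary either is a vertex of the surface or has angle less than $\pi$. So a closed geodesic that is pushed sideways until it touches the boundary touches a vertex, which proves the claim. If the cylinder is simple, the move grafts and then shrinks a non-vertical saddle connection across the cylinder to a point. This removes the cylinder and glues its two boundary circles together.

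\para{Step 5: choosing moves}
Fix a sufficiently large constant $C=C(k)$. Let $B_t$ be the following flag complex. Its vertices are the moves whose support consists of at most $C$ intervals, containing at most $C\sqrt d$ corners. Two moves are adjacent if their supports are disjoint and their saddle connections have no nearest prong in common. These conditions persist at nearby parameters.

Any $2k+2$ moves have a common neighbor. To see this, we need a move whose support avoids $O(1)$ given intervals and points, containing $O(\sqrt d)$ corners.

In case (I), divide the slits into at most $\sqrt d/10$ blocks, each with $O(\sqrt d)$ corners. Discard the $O(1)$ blocks that meet the given set, a corner of a non-ordinary rectangle, or an edge of length at most $T$. At least $d/2-O(\sqrt d)$ rectangles with $|\im z_a|<T$ have each horizontal side inside a remaining block. There are at most $d/100$ pairs of blocks, so two of these rectangles use the same pair. They give a transfer.

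In case (II), the total number of corners in the supports of the cycles is $O(d)$. So a definite proportion of the cycles have supports with $O(1)$ corners, and each such support meets $O(1)$ others. Only $O(\sqrt d)$ of them meet the given set or fail to be regular. Choose $m$ of the rest with disjoint supports. One of them gives a simple cylinder, by the last assumption in Step 3.

Now apply Lemma \ref{lem:select}, and on $X_t$ perform each move $v$ up to time $\lambda_v(t)$. The moves have disjoint supports, so they can be performed simultaneously. By Remark \ref{rem:converge}, this is a homotopy in $\hX(S)$ that ends in $D$.
\end{proof}

\subsection{Removing the symmetric loci}
The homotopy just constructed may pass through symmetric surfaces. We correct for this in homology.

\begin{proposition}\label{prop:onto}
If $g(S)$ is large, then $H_k(D^\circ)\to H_k(\hX^\circ(S))$ is onto.
\end{proposition}

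\begin{proof}
By Proposition \ref{prop:push} and the five lemma, it suffices to show that $H_i(D,D^\circ)\to J_i(S)$ is an isomorphism for $i\le k+1$. By the Mayer--Vietoris spectral sequence, this holds if for each $q\le k+1$ the complex
\begin{equation}\label{eq:complex}
J_q(S)\longleftarrow\bigoplus_{|\sigma|=1}J_q(S/\sigma)\longleftarrow\bigoplus_{|\sigma|=2}J_q(S/\sigma)\longleftarrow\cdots
\end{equation}
is exact at the terms with $|\sigma|\le k+2$. By Lemma \ref{lem:prym}, applied with a larger $k$, the terms involved have bases indexed by pairs $(\sigma,\iota)$ with $2c(\iota)=q$.

\para{Step 1: a filtration}
Given $(\sigma,\iota)$, call a chord $e\in\sigma$ \emph{free} if its scars lie at zeros of $S/\sigma$, in sectors that contain no other scar and are exchanged by $\iota$.

A free chord can be opened symmetrically. So $\iota$ extends to an involution $\iota'$ that reverses the chord and has the same invariant cohomology. The corresponding face map sends $j_\iota$ to $j_{\iota'}$. The vertices produced by this opening are zeros, and each other chord is free afterwards exactly when it was free before.

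Now let $e$ be any chord of $\sigma$. Represent $j_\iota$ by a small disc at a generic $X\in F_\iota$. The image of $j_\iota$ under opening $e$ involves only those $j_{\iota'}$ for which $F_{\iota'}$ passes near $X$. If $e$ has an end at a marked point, then opening it changes neither the underlying surface nor the involution. Otherwise $e$ is the shortest saddle connection between zeros, so $\iota'$ reverses it and $\iota$ exchanges its scars. These scars lie at zeros, since the marked points of $X$ are generic. In both cases the other free chords stay free.

Filter \eqref{eq:complex} by the number of chords that are not free. In the associated graded complex, only the faces that open free chords survive. This complex is a direct sum over the pairs $(\sigma_0,\iota_0)$ having no free chord. The summand is a shifted augmented chain complex of a simplicial complex $L$. A simplex of $L$ is a simplex $\tau\in K(S/\sigma_0)$ whose chords are $\iota_0$-invariant once marked points are forgotten, and are free once $\tau$ is collapsed. Each such $\tau$ of bounded size gives exactly one generator, by Lemma \ref{lem:prym}. It remains to show that $L$ is $(k+1)$-connected.

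\para{Step 2: invariant chords}
Since $c(\iota_0)$ is bounded, $S/\sigma_0$ has boundedly many zeros. So one of them has large order, and $\iota_0$ has many fixed points. As colors, choose many pairwise non-adjacent $\iota_0$-orbits of prongs of this zero, none bounding a sector with a scar. In the quotient by $\iota_0$, an arc from a color to a branch point lifts to an invariant arc. Its two halves contribute oppositely to the winding number, so it is a chord.

Let $A_\tau$ consist of the arc systems that are disjoint from $\tau$, avoid the colors at or next to the prongs of $\tau$, and become lifts of simplices of (A3) when marked points are forgotten. Forgetting a marked point is a homotopy equivalence on such complexes, since its fibers are trees, as in \cite[\S7]{KLS}. So (A3) gives condition (2) of Lemma \ref{lem:color}, with $k+1$ in place of $k$.

Let $\rho$ be a rainbow simplex of $A_\tau$ of bounded size; only these enter the proof of that lemma. Cutting the quotient along the images of $\tau\cup\rho$ leaves a connected surface with branch points, so $\tau\cup\rho$ does not separate. The chords of $\rho$ are adjacent only to unused prongs, and their scars lie on an orbit of vertices with many prongs. Thus $\tau\cup\rho\in L$, and Lemma \ref{lem:color} applies.
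\end{proof}

\section{Surgery at a zero}\label{sec:gadgets}

From now on $k\ge0$ is fixed. Write
\[
A(S)=\widetilde H_k(\X^\circ(S)),\qquad o_\sigma\colon A(S/\sigma)\to A(S),
\]
where $o_\sigma$ is induced by the inclusion $\hX^\circ(S/\sigma)\subset\hX^\circ(S)$.

\subsection{Gadgets}
Let $p$ be a zero of order $m$ of a framed surface $Y$. A \emph{gadget} at $p$ is a meromorphic differential $G$ on a connected curve with a single pole, of order $m+2$. Its residue vanishes, so near the pole it is a flat cone with the same angle as $p$. Given $X\in\X(Y)$, we can therefore replace a neighborhood of $p$ by a small copy of $G$. For a compact subset of $\X^\circ(Y)$ and a small enough copy, the resulting surfaces are not symmetric. This defines a map
\[
G_*\colon A(Y)\to A(Y\#G).
\]
Whether $G_*$ is zero depends only on the component of the stratum containing $G$. By Boissy \cite[Theorem 1.2]{B}, such a stratum of genus at least $3$ has at most one hyperelliptic component, which requires $m$ to be even and all of whose members are symmetric. It has one other component, or two distinguished by spin parity if all orders are even. We call $G$ hyperelliptic if it lies in a hyperelliptic component.

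\begin{lemma}\label{lem:open}
Let $Y=S/\tau$, and suppose that every scar of $\tau$ lies at a marked point or at a given zero $p$. Then, after marked points are forgotten, $o_\tau=G_*$ for a gadget $G$ at $p$ of genus $g(S)-g(Y)$. This gadget is not hyperelliptic if
\begin{enumerate}
\item[(a)] some chord of $\tau$ has its scars at different vertices, or
\item[(b)] $\tau$ contains a skew loop.
\end{enumerate}
\end{lemma}

\begin{proof}
Forgetting the marked points of $Y$ is a homotopy equivalence. Over compact sets it has a section that puts them in a fixed small configuration inside one sector at $p$. The chords can then be opened without changing the surface outside a small disc around $p$, because $\tau$ does not separate the corresponding subsurface of $S$. So $G$ is obtained by opening $\tau$ in a cone with marked points. Give the chords very small real periods that are independent over $\Q$.

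Suppose that $G$ is hyperelliptic. In case (a), some zeros of $G$ tend to a marked point as the chords shrink, and no zeros tend to its antipode in the cone. This contradicts symmetry. In case (b), the involution sends the skew loop to a union of chords of the same total length, hence to itself. Its ends are then antipodal, a contradiction.
\end{proof}

\subsection{Non-hyperelliptic gadgets}

\begin{proposition}\label{prop:nonhyp}
Put $j(h)=4h+2k+7$. If $g(Y)\le h$ and $G$ is a non-hyperelliptic gadget of genus at least $j(h)$, then $G_*=0$.
\end{proposition}

\begin{proof}
We may assume that $Y$ has no marked points and $g(Y)\ge3$. Put $j=4h+2k+4$. On the sphere, the differential
\[
B=\frac{w^{m+2j}\,dw}{(w^j-1)^2}
\]
has one zero, $j$ double poles, and a pole of order $m+2$ at infinity. The last has no residue, since $j>m+1$. So a copy $\epsilon B$ can be inserted at $p$. This maps compact subsets of $\X^\circ(Y)$ into a marked meromorphic stratum $\mathcal N$ of genus $g(Y)$ with $j$ double poles. By Proposition \ref{prop:RR} and the argument of Lemma \ref{lem:basic}(1), $\mathcal N$ is $k$-acyclic.

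Fix a flat torus $E$ with a set of $j$ points that no involution $w\mapsto c-w$ preserves. A surface in $\mathcal N$ can be closed up using a large copy $rE$, as follows. Cut off each double pole along a large, nearly square polygon. Remove matching polygons around the $j$ points of $rE$, and glue. The polygons fail to close up by amounts given by the residues. These amounts sum to zero, so they are absorbed by a small linear perturbation of a triangulation of the holed torus. On a compact subset of $\mathcal N$, this construction is defined for all large $r$. The resulting surfaces are not symmetric for large $r$, since after rescaling they converge to $E$ with its $j$ points identified.

Let $x$ be a reduced $k$-cycle in $\X^\circ(Y)$. Let $x(\epsilon,r)$ be the result of inserting $\epsilon B$ and closing up with $rE$. It is defined for $r\ge C\epsilon$, where $C$ is a large constant. The cycle $x(\epsilon,C\epsilon)$ represents $(G_0)_*x$, where $G_0$ is the gadget of genus $j$ made from $B$ and $CE$. As above, $G_0$ is not symmetric.

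For small $\epsilon$, no surface of $x(\epsilon,r)$ is symmetric, whatever the value of $r$. Indeed, a symmetry fixes the zero of $B$, which has the largest order. Outside a small ball around that zero it preserves the part that comes from $Y$, since the other parts have genus at most one. As $\epsilon\to0$, we would obtain a symmetry of a surface of $x$.

Fix such an $\epsilon$. The image of $x$ in $\mathcal N$ bounds a compact chain. So $x(\epsilon,r)$ bounds in $\X^\circ(Y\#G_0)$ for large $r$, and $(G_0)_*=0$.

Finally, insert at the zero of $G_0$ a small gadget $G_1$ with the same zero orders as $G$. It has genus at least $3$. The result is not symmetric. Spin parity is additive under insertion, so we can choose $G_1$ to make the result lie in the component of $G$. Hence $G_*$ factors through $(G_0)_*$.
\end{proof}

\subsection{Hyperelliptic gadgets}
For a zero $p'$ of $S$, let $D_R^\circ(S,p')\subset\hX^\circ(S)$ be the set where at least $R$ skew loops at $p'$ are collapsed.

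\begin{proposition}\label{prop:pinch}
Let $Y$ have no marked points, let $p$ be a zero of even order, and let $R\ge1$. There are hyperelliptic gadgets $G$ at $p$, with a single zero $p'$ of arbitrarily large order, such that the image of $G_*$ is contained in the image of $\widetilde H_k(D_R^\circ(Y\#G,p'))$.
\end{proposition}

\begin{proof}
Choose a finite complex $P$ and a homotopy equivalence $P\to\X^\circ(Y)/\Gamma$, written $t\mapsto X_t$. We construct a homotopy over $P$. It lifts to the $\Gamma$-cover of $P$, which carries all of $A(Y)$.

\para{Step 1: symmetric polygons}
A \emph{symmetric polygon} in $X$ is a polygonal disc $\Omega$ that has $p$ in its interior, contains no other zero, and has an isometric involution $x\mapsto\bar x$ extending the antipodal map at $p$. The involution has derivative $-1$, because the order of $p$ is even. We require $\Omega$ to be embedded, except that some pairs of corners may touch. We call these pairs \emph{pinches}.

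Suppose that $\Omega$ has $2M$ sides, with $M$ even. Remove its interior and glue opposite sides by translation. Call the result $X_\Omega$. If there are no pinches, all the corners become a single zero $p'$. They occur around it in the order $i,\ i+M+1,\ i+2,\dots$, and corner $i$ is antipodal to corner $i+M$. For a small polygon, this construction is the insertion of a hyperelliptic gadget.

We start with a small regular polygon $\Omega^0_t$ and enlarge it continuously until it has $R$ pinches for every $t$. We may subdivide sides in fixed ratios whenever we wish, provided we subdivide the earlier part of the homotopy in the same way. This only increases the genus of the gadget.

\para{Step 2: detecting asymmetry}
Let $\varphi_s$ be the straight-line flow in a direction $\theta$. A \emph{witness} in direction $\theta$ is a pair $(x,s)$, with $s\in\R$, such that $x$ and $\varphi_sx$ lie in the interior of $\Omega^0$, and $\varphi_{-s}\bar x$ is defined and differs from $\overline{\varphi_sx}$. Witnesses persist under small changes of $x$ and $t$.

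Every non-symmetric $X$ has a witness. Choose a non-vertical $\theta$ that is parallel to no nonzero relative period. The flow then has no saddle connection and is minimal. Suppose that there is no witness, and let $x\ne p$ be interior to $\Omega^0$. If the forward orbit of $x$ is infinite, then so is the backward orbit of $\bar x$. For otherwise the orbits on its two sides would part at a zero and follow distinct separatrices, and they could not both be near $\overline{\varphi_sx}$ at a later return time $s$. The same holds with time reversed. If both orbits end at zeros, after times $s$ and $s'$, then $(s-s')e^{i\theta}$ is a relative period, so $s=s'$. Therefore $\varphi_sx\mapsto\varphi_{-s}\bar x$ is a well-defined involution of the complement of the zeros, with derivative $-1$. This makes $X$ symmetric, a contradiction.

So $P$ is covered by finitely many compact sets $C$, each with a non-vertical direction $\theta$ in which every surface near $C$ has a witness.

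\para{Step 3: adding a pinch over $C$}
Let $\Omega_t\supset\Omega_t^0$ be any continuous family of symmetric polygons. A \emph{gap} is a segment avoiding the zeros that meets $\Omega$ exactly in its endpoints, neither of which is a corner. A \emph{site} consists of a gap $[x,y]$, an interior point $w$ of it, and the two segments from $\bar x$ and $\bar y$ with vectors $x-w$ and $y-w$. We require these two segments to avoid the zeros, the gap and each other, and to meet $\Omega$ only at their initial points.

For $t$ near $C$ there is a site in direction $\theta$. Follow the two trajectories of a generic witness. They are mirror images until the first crosses a gap $[x,y]$ for which the corresponding piece of the second is not a gap from $\bar x$ to $\bar y$. If that piece returns to $\Omega$ before its end, exchange the roles of the trajectories and use the shorter gap. In either case we obtain a gap $[x,y]$ such that the opposite segment from $\bar x$ has its interior outside $\Omega$ and does not end at $\bar y$. In particular $y\ne\bar x$. Any $w$ close to $y$ now gives a site.

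Each site lies in an interval of parallel sites, and only finitely many of them meet a given segment in direction $\theta$. By compactness, there are $\ell$ and $\beta>0$ with the following property. For $t$ in a compact neighborhood of $C$, any $6\dim P+6$ segments of length at most $\ell$ and direction within $\beta$ of $\theta$ are avoided by some site of length less than $\ell$ in direction $\theta$. We extend a site to nearby parameters by keeping fixed the ratios in which $x$ and $y$ divide their sides. Now apply Lemma \ref{lem:select} to the local families of sites with length less than $\ell$ and direction within $\beta$ of $\theta$, with adjacency given by disjointness. Cut off the functions $\lambda_v$ outside $C$.

For each selected site, subdivide $\partial\Omega$ at $x,y,\bar x,\bar y$ and at points very close to them on either side. Move the corners $x$ and $y$ a fraction $\lambda_v(t)$ of the way to $w$, and move $\bar x$ and $\bar y$ by the opposite vectors. This adds disjoint thin triangles to $\Omega_t$. Where $\lambda_v=1$, the corners $x$ and $y$ form a pinch, and $\bar x$ and $\bar y$ touch nothing. Earlier pinches are unaffected.

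Do this $R$ times for each $C$, and then subdivide all sides finely. Now each $\Omega_t$ has at least $R$ pinches. Each pinch collapses a non-vertical saddle connection, namely what remains of its gap. The ends of these saddle connections are separated around $p'$ by many corners of angle $\pi$, so they have distinct prongs, and all corners become zeros of $X_\Omega$. The two sides of a pinch at $x$ are still joined through the corner $\bar x$, so $X_\Omega$ is connected. Remark \ref{rem:converge} shows that we have a homotopy in $\hX(Y\#G)$. The collapsed chords are skew loops because $y\ne\bar x$.

\para{Step 4: no symmetry appears}
It remains to arrange that no surface $X_\Omega$ in the homotopy has a symmetry $\iota$. If $\Omega$ has no pinch, then $\iota$ fixes $p'$, the zero of largest order, and is antipodal there. So $\iota$ agrees with $x\mapsto\bar x$ on $\partial\Omega$. It then extends to a symmetry of $X_t$, which is impossible.

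To handle pinches, make one last subdivision. At well separated places, introduce very short pairs of opposite sides, of very different lengths. Use more pairs than there are selected sites, and keep $M$ even. By compactness, these sides and the nearly closed gaps are the only very short saddle connections throughout the homotopy. So $\iota$ preserves one of the short sides, and it agrees with $x\mapsto\bar x$ along that side. Opposite corners have equal angles, so this agreement propagates along $\partial\Omega$ until it reaches a pinched corner $x$.

The corner $\bar x$ is not pinched. Hence $\iota$ sends a side adjacent to the partner $y$ of $x$ to a saddle connection that leaves $\bar x$ strictly inside its exterior angle. Over the compact set of parameters where this pinch is closed, such a ray meets no zero or corner for a definite distance, independent of the subdivision. For a fine enough subdivision the side is shorter than this distance, which is a contradiction.
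\end{proof}

\section{Concluding the proof of Theorem \ref{A}}\label{sec:proof}

\begin{theorem}\label{thm:main}
For every $k$, the space $\X^\circ(S)$ is $k$-acyclic for all framed surfaces $S$ of large genus.
\end{theorem}

\begin{proof}
We induct on $k$. The case $k=-1$ is Lemma \ref{lem:basic}(3). Assume the theorem for $k-1$. We must show that $A(S)=0$.

\para{Step 1: generation in bounded genus}
Cover $D^\circ$ by the sets $\hX^\circ(S/e)$. In large genus, the intersections of at most $k+2$ of them are empty or $(k-1)$-acyclic, by induction. The nerve agrees with $K(S)$ in dimensions up to $k+1$, so it is $k$-connected by Lemma \ref{lem:K}. The Mayer--Vietoris spectral sequence then shows that the groups $A(S/e)$ generate $\widetilde H_k(D^\circ)$.

By Proposition \ref{prop:onto}, there is a $g_1\ge4$ such that they generate $A(S)$ whenever $g(S)>g_1$. Iterating, $A(S)$ is generated by the images of the maps $o_\sigma$ with $g(S/\sigma)=g_1$.

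\para{Step 2: from chords to gadgets}
Put $R=2g_1(j(g_1)+1)$ and $g_2=g_1+R$. Let $g(S/\sigma)=g_1$. Form the graph on the vertices of $S/\sigma$ in which each chord of $\sigma$ is an edge joining its two scars. Let $\sigma_1$ be a maximal forest in this graph.

Suppose that $|\sigma_1|\ge R$. There are fewer than $2g_1$ zeros, so fewer than $2g_1$ edges of $\sigma_1$ join two zeros. Hence some $j(g_1)$ edges of $\sigma_1$ together meet at most one zero. Open these first. By Lemma \ref{lem:open}(a) and Proposition \ref{prop:nonhyp}, $o_\sigma=0$.

Suppose instead that $|\sigma_1|<R$, and open $\sigma_1$. This gives a surface $Y$ of genus at most $g_2$, on which each remaining chord has both scars at the same vertex. Group the chords by this vertex, and add those at marked points to the group of one of the zeros. Any group may be opened next. So by Lemma \ref{lem:open}, for each zero $p$ of $Y$ the map $o_\sigma$ factors through $(G_p)_*$ for a gadget $G_p$ at $p$. These gadgets satisfy
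\begin{equation}\label{eq:genus}
\sum_p g(G_p)=g(S)-g(Y).
\end{equation}
Each zero of $S$ belongs to one of the $G_p$, together with all the chords of $\sigma\setminus\sigma_1$ that end on it.

\para{Step 3: skew loops}
Let $p'$ be a zero of $S$ of large order. We claim that $\widetilde H_k(D_R^\circ(S,p'))\to A(S)$ is zero.

Cover $D_R^\circ(S,p')$ by the sets $\hX^\circ(S/\sigma_0)$, where $\sigma_0\in K'(S,p')$ has $R$ vertices. In the relevant range of degrees, the nerve has the homology of the poset of simplices of $K'(S,p')$ with at least $R$ vertices. Add the smaller simplices to this poset in decreasing order of size. Each is attached along its link, which is $k$-connected by Lemma \ref{lem:K}, and the end result is $k$-connected. So the poset is $k$-connected. As in Step 1, it follows that the groups $A(S/\sigma_0)$ generate $\widetilde H_k(D_R^\circ(S,p'))$.

By Step 1 applied to $S/\sigma_0$, it now suffices to show that $o_\sigma=0$ whenever $\sigma\supset\sigma_0$ and $g(S/\sigma)=g_1$. By Step 2 we may assume that $|\sigma_1|<R$. Then the gadget $G_p$ containing $p'$ contains a loop of $\sigma_0$, so it is not hyperelliptic by Lemma \ref{lem:open}(b). Its genus is at least $j(g_2)$, because $p'$ has large order and $p$ has order less than $2g_2$. Proposition \ref{prop:nonhyp} gives $o_\sigma=0$, which proves the claim.

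\para{Step 4: conclusion}
Let $Y$ have genus at most $g_2$ and no marked points, and let $p$ be a zero of even order. By Proposition \ref{prop:pinch} and Step 3, $G_*=0$ for some hyperelliptic gadget $G$ at $p$ with a single zero. Every hyperelliptic component of larger genus contains a gadget obtained by inserting a hyperelliptic gadget at the zero of $G$. So all such gadgets induce zero as well.

Up to isomorphism there are finitely many pairs $(Y,p)$. Together with Proposition \ref{prop:nonhyp}, this gives a number $N$ such that every gadget of genus at least $N$ induces zero on $A(Y)$ whenever $g(Y)\le g_2$. If $g(S)\ge g_2+2g_2N$, then one of the gadgets in \eqref{eq:genus} has genus at least $N$. So all the maps $o_\sigma$ of Step 1 vanish, and $A(S)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\T^\circ(\phi)\subset\T_{g,n}$ be the locus of non-symmetric differentials with framing $\phi$. It is $k$-acyclic by Theorem \ref{thm:main} and Lemma \ref{lem:basic}(1). In particular it is connected, so its quotient by $\PMod[\phi]$ is $\PP\cH^\circ$. Hence it is the homotopy fiber of $\PP\cH^\circ\to B\PMod[\phi]$, and the theorem follows from the Serre spectral sequence.
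\end{proof}

\section{More on the Prym loci}\label{sec:more}

Theorem \ref{B} is uniform in $\kappa$, but the Prym loci depend on the arithmetic of the partition. A symmetry can fix only zeros of even order, and $2c(F)\ge n-2$. This gives the following.

\begin{corollary}
Let $g$ be large in terms of $k$. Suppose that $n>k+2$, or that some odd number occurs in $\kappa$ an odd number of times. Then $\PP\cH\to B\PMod[\phi]$ is an isomorphism on cohomology in degrees at most $k$, with any coefficients. In these degrees $H^*(\PP\cH;\Q)=\Q[\eta]$.
\end{corollary}

A Prym locus is a divisor exactly when $h=0$ and $\nu=2$. Such a divisor consists of hyperelliptic curves, and $\kappa$ is then of the form $(2a,2b)$, $(2a,b,b)$ or $(a,a,b,b)$.

\begin{corollary}
For large $g$, the class $\eta$ and the hyperelliptic divisors form a basis of $\Pic(\PP\cH)\otimes\Q$.
\end{corollary}

\begin{proof}
By Theorem \ref{B}, these classes form a basis of $H^2(\PP\cH;\Q)$, and $H^1(\PP\cH;\Q)=0$. Hence a smooth compactification has vanishing first Betti number, and its rational Picard group injects into its second cohomology. Dividing both groups by the boundary divisors shows that $\Pic(\PP\cH)\otimes\Q$ injects into $H^2(\PP\cH;\Q)$.
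\end{proof}

The tautological ring of $\PP\cH$ is generated by $\eta$ \cite{Ch}, so the hyperelliptic divisors are not tautological. We end with the minimal stratum. Write $\mathcal Q(\cdots)$ for a stratum of quadratic differentials.

\begin{corollary}
Let $\cH^\epsilon$ be the non-hyperelliptic component of $\cH(2g-2)$ with spin parity $\epsilon\in\Z/2\Z$. If $g$ is large in terms of $k$ and $0<i\le k$, then
\[
H^i(\cH^\epsilon;\Q)\cong\bigoplus_{\substack{h\ge1\\ h\equiv\lfloor(g+1)/2\rfloor+\epsilon\ (\mathrm{mod}\ 2)}}H^{i-4h}\big(\mathcal Q(2g-3,-1^{2g+1-4h});\Q\big).
\]
In particular the first three Betti numbers vanish for large $g$. The fourth Betti number of the odd component is $1$ if $g\equiv0,3\pmod4$ and $0$ otherwise. For the even component the two cases are exchanged.
\end{corollary}

\begin{proof}
The Prym loci with quotient genus $h$ are the components of the displayed stratum, and they have codimension $2h$. It remains to find their parity. Let $\pi\colon X\to C$ be the double cover, and let $p$ be the zero. Then $\pi_*\mathcal O_X=\mathcal O_C\oplus L^{-1}$, where $\deg L=g+1-2h$, and
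\[
\pi_*\mathcal O_X((g-1)p)=\mathcal O_C\big(\lfloor\tfrac{g-1}2\rfloor\pi(p)\big)\oplus L^{-1}\big(\lceil\tfrac{g-1}2\rceil\pi(p)\big).
\]
For large $g$, the first summand is non-special and the second has negative degree. So the parity is $h^0(X,(g-1)p)=\lfloor(g+1)/2\rfloor-h$ modulo $2$, and the formula follows from Theorem \ref{B}. For the last claims, note that the stratum with $h=1$ is connected \cite{L}.
\end{proof}

\end{document}
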